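\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\me}{\mathbb{E}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}

\begin{document}

\title[Rotation factors and topological mixing]{Rotation factors and topological mixing of interval exchanges and substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every interval exchange transformation and almost every translation flow of genus at least two is topologically mixing. For a primitive substitution, on any alphabet, whose Perron eigenvalue has another conjugate outside the closed unit disk, we prove that rotation factors are the only obstruction to topological mixing. Both results come from a criterion on the return times to a nested sequence of sets. We also show that a correlation of these systems stays away from its mean on only $N^{o(1)}$ unit intervals of time in $[0,N]$.
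\end{abstract}

\maketitle

\section{Introduction}

Consider an action $\Aa$ of $\mz$ or $\mr$ on a metric space $X$. A {\it rotation factor} is a non-constant continuous map $f:X\to\mr/\mz$ such that $f(\Aa(t,x))=f(x)+t\omega$ for some $\omega$. The action is {\it topologically mixing} if, for any non-empty open sets $U$ and $V$, the set $\Aa(t,U)$ meets $V$ for every large $t$. A rotation factor prevents topological mixing. For a minimal action on a compact space, the absence of rotation factors only guarantees that $\Aa(t,U)$ meets $V$ on arbitrarily long intervals of times.

We compare these properties for two classical families.

\begin{itemize}
\item Let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$ and $\lambda$ a positive probability vector. The associated {\it interval exchange} cuts $[0,1)$ into intervals of lengths $\lambda_1,\dots,\lambda_d$ and reorders them according to $\pi$. It is a return map of the vertical flow on a translation surface, whose genus depends only on $\pi$.
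\item Let $\tau$ be a primitive {\it substitution} on $\{1,\dots,d\}$. The sequences whose finite words all occur in the words $\tau^n(a)$ form a minimal and uniquely ergodic subshift.
\end{itemize}

In both cases a positive vector $h\in\mr^d$ defines a suspension flow, with roof $h(a)$ over the interval or letter $a$. Translation flows and substitution tiling flows are of this form.
\medskip

{\it Our question is whether such a system, when it has no rotation factor, must carry an open set across any other one at every large time.}
\medskip

Rotation factors themselves are well understood. Cortez, Gambaudo and Maass \cite{CGM}, extending \cite{BDM}, detect them from the return times to a nested sequence of sets (see also \cite{DFM}). Much less is known about the question above. Interval exchanges are never mixing \cite{Ka}, and Avila and Forni \cite{AF} proved that in genus at least two almost all interval exchanges and translation flows are weakly mixing. Chaika \cite{Ch} constructed a topologically mixing interval exchange, and Chaika and Fickenscher \cite{CF} obtained a residual set of them in each non-degenerate Rauzy class with $d\geq4$. To our knowledge, no set of positive measure was known. Substitution subshifts are never mixing either, but some are topologically mixing \cite{DK}. Kenyon, Sadun and Solomyak \cite{KSS} answered the question for substitutions on two letters with no eigenvalue of modulus one.

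We give a positive answer for almost every interval exchange and translation flow of genus at least two, and for every primitive substitution whose Perron eigenvalue is neither a Pisot nor a Salem number. The proof compares two counts. One very large time at which $U$ misses $V$ produces, at a scale $H$, a power of $H$ different shifts for which $U$ and $V$ miss each other along a piece of orbit of length $H$. On the other hand, a spectral estimate allows only $H^{o(1)}$ such shifts.

This comparison is carried out in Section \ref{comb}, for a general nested sequence of cross-sections. Section \ref{main} contains the main statement (Theorem \ref{theorem}) and its proof, most of which is devoted to the spectral estimate.

\section{Combinatorics and spectrum of return times}\label{comb}

We write $e(x)=e^{2\pi ix}$, $\hat f(\omega)=\int f(t)e(-\omega t)\,dt$ and $\langle v,w\rangle=\sum_av(a)w(a)$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector or the length of a subset of $\mr$, and $\tn{\cdot}$ denotes the distance to the nearest integer point. The positive constants $c$ and $C$ may change from line to line.

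Let $(Y,\mu,\Aa)$ be an ergodic probability preserving flow. Borrowing a term from \cite{CGM}, we call {\it combinatorial data} a sequence of cross-sections $\Cc_0\supseteq\Cc_1\supseteq\cdots$, each one partitioned into pieces $\Cc_n(1),\dots,\Cc_n(d)$, such that:
\begin{itemize}
\item the first return time to $\Cc_n$ is a constant $h_n(a)$ on $\Cc_n(a)$;
\item all the points of $\Cc_{n+1}(a)$ visit the same sequence of pieces of $\Cc_n$, from time $0$ until just before their return to $\Cc_{n+1}$.
\end{itemize}
Let $M_n(a,b)$ be the number of visits to $\Cc_n(b)$ in this sequence. Then $h_{n+1}=M_nh_n$. We put $H_n=\min_ah_n(a)$. The sets $\{\Aa(t,x):x\in\Cc_n(a),\ 0\leq t<h_n(a)\}$ are the {\it towers} of level $n$. Throughout this section the data is {\it balanced}, which means that:
\begin{itemize}
\item[(B1)] the entries of $M_n$ are at least $2$, and $h_n(a)\leq C_0H_n$ for a constant $C_0$;
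\item[(B2)] $\log H_{n+1}/\log H_n\to1$;
\item[(B3)] for some $c>0$ and infinitely many $n$, every tower of level $n$ has measure at least $c$.
\end{itemize}

A {\it box} of level $n$ is a set $V=\{\Aa(t,x):x\in\Cc_n(a),\ t\in J\}$, where $J\subseteq[0,h_n(a))$ is an interval with distinct rational endpoints. We put $g_V=1_V-\mu(V)$.

We fix a point $y\in Y$ and read sets and functions along its orbit, so that they become subsets of $\mr$ and functions on $\mr$. The visits to $\Cc_n$ cut $\mr$ into intervals, the {\it $n$-blocks}, with labels in $\{1,\dots,d\}$. We choose $y$ so that every bounded interval lies in some block, and so that Birkhoff's theorem holds at $y$ for the functions $1_U\cdot g_V(\Aa(s,\cdot))$, where $U,V$ are boxes and $s$ is rational. Almost every point has these properties.

Let $V$ be a box of level $n_0$ and let $g$ be one of the functions $1$, $1_V$, $g_V$. For $n\geq n_0$, the restriction of $g$ to an $n$-block is determined, up to translation, by the label. For such $n$ and for a bounded interval $I$ we define
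$$m_n(\omega)=\max_{B\ n\text{-block}}\frac{|\widehat{g1_B}(\omega)|}{|B|},\qquad d\sigma_I(\omega)=\frac{|\widehat{g1_I}(\omega)|^2}{|I|}\,d\omega .$$
The measure $\sigma_I$ has mass at most $1$. The next lemma gathers standard tools. The first item is the return word estimate used by Bufetov and Solomyak \cite{BS}, and the second follows Gallagher \cite{Ga1,Ga2}.

\begin{lem}\label{basic}
\begin{itemize}
\item[(i)] $m_{n+1}\leq m_n$. If every $(n+1)$-block contains two $n$-blocks with the same label whose origins are at distance $q>0$, then
$$m_{n+1}(\omega)\leq\Big(1-\frac{H_n}{C_0H_{n+1}}\tn{\omega q}^2\Big)m_n(\omega).$$
\item[(ii)] If $Z\subset\mr$ has at most $K$ points in each interval of length $1/H_n$, then $\sum_{\omega\in Z}m_n(\omega)^2\leq CK$ and, for $0<W\leq|I|$,
$$\sigma_I\big(Z+[-1/W,1/W]\big)\leq C\sum_{\omega\in Z}m_n(\omega)^2+CK(H_n/W)^2 .$$
\item[(iii)] $\sigma_I(\{|\omega|>A\})\leq C/A$ for $A\geq1$ and $|I|\geq1$.
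\item[(iv)] If the spectral measure of $g$ has no atoms, then $m_n\to0$ uniformly on compact sets.
\end{itemize}
\end{lem}

\begin{proof}
(i) Cut an $(n+1)$-block into $n$-blocks and use the triangle inequality. For the two distinguished blocks, use $|1+e(x)|\leq2-\tn x^2$.

(ii) If $|f|\leq1$ and $f$ is supported in an interval of length $C_0H_n$, then
\begin{equation}\label{sieve}
\sum_{\omega\in Z}|\hat f(\omega)|^2\leq CKH_n^2 .
\end{equation}
To see this, translate the interval to the origin, bound $|\hat f(\omega)|^2$ by the integral of $H_n|\hat f|^2+2|\hat f\hat f'|$ over $[\omega,\omega+1/H_n]$, and use Plancherel's formula. This gives the first assertion. Next, $|\int_0^{W/2}e(\xi t)\,dt|\geq W/\pi$ for $|\xi|\leq1/W$, so Plancherel's formula gives
$$\sigma_I\big([\omega-1/W,\omega+1/W]\big)\leq\frac{\pi^2}{W^2|I|}\int_\mr\Big|\int_{I\cap[u,u+W/2]}g(t)e(-\omega t)\,dt\Big|^2du .$$
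The relevant $u$ form a set of length at most $2|I|$. In the inner integral, the complete $n$-blocks contribute at most $Wm_n(\omega)$. At most two incomplete blocks remain. We sum over $\omega\in Z$ and apply (\ref{sieve}) to them.

(iii) The step function $g1_I$ has at most $C|I|$ jumps, so $\int|e(\omega t)-1|^2d\sigma_I\leq Ct$ for $t>0$. Average over $t\in[0,1/A]$.

(iv) Suppose that $m_n(\omega)\geq c$ for all $n$, the maximum being reached at the label $a=a(n)$. If $x$ has height at most $ch_n(a)/4$ in the corresponding tower, the average of $g(\Aa(t,x))e(-\omega t)$ over $[0,h_n(a)]$ has modulus at least $c/2$. By (B3), this contradicts von Neumann's theorem. So $m_n$ decreases to $0$ pointwise, and Dini's theorem applies.
\end{proof}

The intervals $[j2^{-k},(j+1)2^{-k})$ are called {\it $k$-cells}. A Borel set is {\it $(k,Q)$-thin} if it meets each $k$-cell in a set of diameter at most $2^{-k}/Q$. An integer $k\geq0$ is {\it $(\eps,Q)$-good} if $\sigma_I(\Omega)\leq\eps$ for all $(k,Q)$-thin sets $\Omega$ and all intervals $I$ with $|I|\geq2^kQ$.

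We say that $g$ is {\it diffuse} if, for every $\eps>0$, there is $Q\geq1$ such that the integers which are not $(\eps,Q)$-good have upper density at most $\eps$. It is {\it strongly diffuse} if $Q$ can be chosen so that there are finitely many of them.

The following proposition is an elementary relative of the theorems on Fourier decay outside sparse sets of frequencies \cite{Ts,Kh}. By a unit interval we mean $[j,j+1)$ with $j\in\mz$.

\begin{prop}\label{few}
Let $g$ be diffuse and $0<\eps<1$. There is a function $\Nn(N)=N^{o(1)}$ with the following property. If $|I|\geq N$ and $F$ is a real function with $\int F^2\leq|I|$, then in any interval of length $N$ the numbers $s$ such that
\begin{equation}\label{large}
\Big|\int F(t)\,(g1_I)(t+s)\,dt\Big|\geq\eps|I|
\end{equation}
lie in at most $\Nn(N)$ unit intervals. If $g$ is strongly diffuse, one can take $\Nn(N)=(\log N)^{O(1)}$.
\end{prop}

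\begin{proof}
It suffices to bound the cardinality of a $1$-separated set $S$ of solutions with diameter at most $N$. Take $0<\eps_1\leq\eps^2/4$ and the corresponding $Q$. Call $k$ {\it usable} if it is $(\eps_1,Q)$-good and $2^kQ\leq N$.

Put $d\rho=|I|^{-1}\,\overline{\hat F}\;\widehat{g1_I}\,d\omega$, so that (\ref{large}) reads $|\int e(\omega s)\,d\rho|\geq\eps$. The Cauchy--Schwarz inequality gives $|\rho|(\Omega)\leq\sigma_I(\Omega)^{1/2}$. Choose an integer $L$ with $8\pi2^{-L}\leq\eps/(64Q^2)$, and define
$$\Sigma_k(s)=\sum_{P\ k\text{-cell}}\Big|\int_Pe(\omega s)\,d\rho\Big|,\qquad\Delta_k(s)=\Sigma_{k+L}(s)-\Sigma_k(s).$$
For $s\in S$, the sequence $\Sigma_k(s)$ is non-decreasing and lies in $[\eps,1]$. Hence $\sum_k\Delta_k(s)\leq L$.
\smallskip

$\bullet$ {\it If $s,s'\in S$ satisfy $2^{k-2}\leq|s-s'|<2^{k-1}$ and $k$ is usable, then $\Delta_k(s)+\Delta_k(s')\geq\eps/(256Q^2)$.}

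Put $\delta=s'-s$. For a $(k+L)$-cell $J$, let $\omega_J$ be its left endpoint and write $\int_Je(\omega s)\,d\rho=a_Ju_J$ with $a_J\geq0$ and $|u_J|=1$. Let $P$ be the $k$-cell containing $J$, and let $\alpha_P$, $\alpha'_P$ be complex numbers of modulus one with the arguments of $\int_Pe(\omega s)\,d\rho$ and $\int_Pe(\omega s')\,d\rho$. The number $e(\omega_J\delta)a_Ju_J$ differs from $\int_Je(\omega s')\,d\rho$ by at most $\pi2^{-L}|\rho|(J)$. Expanding the squares, we get
$$\sum_Ja_J|u_J-\alpha_P|^2=2\Delta_k(s),\qquad\sum_Ja_J|e(\omega_J\delta)u_J-\alpha'_P|^2\leq2\Delta_k(s')+4\pi2^{-L}.$$
Therefore
\begin{equation}\label{phase}
\sum_Ja_J\,|e(\omega_J\delta)-\alpha'_P/\alpha_P|^2\leq4\Delta_k(s)+4\Delta_k(s')+\frac{\eps}{64Q^2}.
\end{equation}
Consider the cells $J$ with $|e(\omega_J\delta)-\alpha'_P/\alpha_P|<1/(4Q)$. On a $k$-cell, $\omega\delta$ varies by less than $1/2$, and $|e(x)-1|\geq4|x|$ for $|x|\leq1/2$. So two such cells in the same $P$ have left endpoints within $2^{-k}/(2Q)$. The union of all these cells is thus $(k,Q)$-thin, and their weights $a_J$ add up to at most $\eps/2$. The other weights add up to at least $\eps/2$. The left side of (\ref{phase}) is then at least $\eps/(32Q^2)$, which proves the claim.
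\smallskip

$\bullet$ {\it Counting.}

Attach to $s\in S$ the set of integers $2\leq k\leq\log_2N+2$ with $\Delta_k(s)\geq\eps/(512Q^2)$. It has at most $r=512Q^2L/\eps$ elements, so this divides $S$ into at most $(\log_2N+2)^r$ classes. Let $b(N)$ be the number of $k$ in this range which are not usable. By the claim, the distances inside a class occupy at most $r+b(N)$ of the ranges $[2^{k-2},2^{k-1})$.

A finite subset of $\mr$ whose distances occupy $j$ such ranges has at most $2^j$ points. Indeed, cutting it at the middle of its convex hull removes the largest range from both halves. Hence
$$\#S\leq(\log_2N+2)^r\,2^{r+b(N)}\leq N^{\eps_1+o(1)},$$
and $\eps_1$ is arbitrarily small. If $g$ is strongly diffuse, $b(N)$ is bounded.
\end{proof}

\begin{cor}\label{corr}
Let $U,V$ be boxes, with $g_V$ diffuse. The times $s\in[0,N]$ with $|\mu(\Aa(s,U)\cap V)-\mu(U)\mu(V)|>\eps$ lie in at most $\Nn(N)$ unit intervals.
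\end{cor}

\begin{proof}
By continuity, it suffices to consider finitely many rational $s$. Apply Proposition \ref{few} with $I=[0,R]$ and $F=1_{U\cap I}$, and let $R\to\infty$.
\end{proof}

To remove the remaining times we need a combinatorial condition. We say that the data has {\it excess} if there are $w\in\mathbb C^d$, $0<\beta<1$ and $\eta>0$ such that the vectors $w_n=M_{n-1}\cdots M_0w$ satisfy:
\begin{itemize}
\item[(E1)] $|w_n|=H_n^{\beta+o(1)}$;
\item[(E2)] for infinitely many $n$, every $v\in\mz^d$ with $|v|\leq H_n^\eta$ and $|\langle v,h_n\rangle|\leq H_n^\eta$ satisfies $\langle v,w_n\rangle=0$.
\end{itemize}
The name refers to the growth of excess for two-letter words in \cite{DK,KSS}. The sliding window in the next proof, and its last step, adapt arguments from \cite{KSS}.

\begin{prop}\label{criterion}
Assume that the data is balanced and has excess. If $U,V$ are boxes and $g_V$ is diffuse, then $\mu(\Aa(T,U)\cap V)>0$ for every large $T$.
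\end{prop}

\begin{proof}
Suppose that $T>0$ and $\mu(\Aa(T,U)\cap V)=0$. Along our orbit, $(U+T)\cap V$ has zero length. Otherwise an overlap of positive length would occur inside one block of high level, hence above every point of the base of a tower. We shall bound $T$.

Let $n$ exceed the levels of $U$ and $V$. For $u\in\mr$, let $B(u)$ be the $n$-block containing $u$ and $o(u)$ its origin. Let $v(u)\in\mz^d$ count, label by label, the $n$-blocks between $o(u)$ and $o(u+T)$. Put
$$s(u)=o(u)+T-o(u+T)=T-\langle v(u),h_n\rangle\ \in(-C_0H_n,C_0H_n).$$

$\bullet$ {\it The integer part of $s(u)$ takes at most $K_n=H_n^{o(1)}$ values, where $K_n$ does not depend on $T$.}

By (B1), $U$ fills at least a fixed proportion of each $n$-block. Hence
$$\int_{B(u)}1_U(t)g_V(t+T)\,dt=-\mu(V)\,|U\cap B(u)|\leq-cH_n .$$
Sort the numbers $u$ according to the label of $B(u)$ and the labels of the $2\lceil2C_0\rceil+1$ consecutive $n$-blocks centered at $B(u+T)$. The number of classes is bounded. Fix $u_0$ in a class and put
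$$I=o(u_0+T)+[-C_0H_n,2C_0H_n],\qquad F(t)=1_{U\cap B(u_0)}\big(t-o(u_0+T)+o(u_0)\big).$$
For every $u$ in this class, the integral above equals $\int F(t)(g_V1_I)(t+s(u))\,dt$. Proposition \ref{few}, with $N=2C_0H_n$, gives the claim.

From now on we fix $n$ as in (E2), with $2K_n\leq H_n^\eta$. This choice is independent of $T$.
\smallskip

$\bullet$ {\it The oscillation of $u\mapsto\langle v(u),w_n\rangle$ is at most $2K_n|w_n|$.}

The function $v$ is a step function whose jumps have norm at most $2$. Form a graph whose vertices are the values of $\lfloor s(u)\rfloor$. For each jump of $v$, draw an edge from the value before the jump to the value after it, and label it by the jump. Crossing an edge backwards changes the sign of its label. This graph is connected.

An edge from $i$ to $i'$ with label $x$ satisfies $|i'-i+\langle x,h_n\rangle|<1$. So the sum $x$ of the labels along a simple cycle satisfies $|x|\leq2K_n$ and $|\langle x,h_n\rangle|\leq K_n$. By (E2), $\langle x,w_n\rangle=0$. The same then holds for every closed walk. Thus $\langle v(u)-v(u'),w_n\rangle$ can be computed along a path with at most $K_n$ edges, and the claim follows.
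\smallskip

$\bullet$ {\it $T$ is bounded.}

Let $\psi$ equal $w(a)/h_0(a)$ on the $0$-blocks with label $a$. Its integral over a $j$-block with label $a$ is $w_j(a)$. Let $\Psi(t)$ be the supremum of $|\int_J\psi|$ over the intervals $J$ with $|J|\leq t$. An interval of length at most $H_k$ is a disjoint union of at most two parts of $0$-blocks and, for each $j\leq k$, of at most $2C_0H_{j+1}/H_j$ blocks of level $j$. By (E1) and (B2),
$$\Psi(t)=t^{\beta+o(1)},$$
the lower bound being given by single blocks.

The integral $\int_u^{u+T}\psi$ differs from $\langle v(u),w_n\rangle$ by at most $CH_n$. So its oscillation in $u$ is at most a constant $\Gamma$ independent of $T$. Its averages over $u=0,T,2T,\dots$ tend to $0$, because $\beta<1$. Hence its modulus is at most $\Gamma$ for all $u$, and
$$\Psi(t)\leq\Gamma t/T+\Psi(T)\qquad\text{for all }t>0.$$
With $t=T^{1+\beta/2}$, this reads $T^{\beta+\beta^2/2+o(1)}\leq\Gamma T^{\beta/2}+T^{\beta+o(1)}$, which fails for large $T$.
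\end{proof}

\section{Main results}\label{main}

For an action preserving a probability $\mu$, two functions $f_1,f_2\in L^2(\mu)$ and $\eps>0$, let $\mathcal E(N)$ be the number of unit intervals which contain a time $t\in[0,N]$ such that
$$\Big|\int f_1(x)f_2(\Aa(t,x))\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\Big|>\eps .$$
Interval exchanges and translation flows carry Lebesgue measure, and substitution systems carry their unique invariant probability.

\begin{teo}\label{theorem}
\begin{itemize}
\item[(i)] Let $\pi$ be an irreducible permutation of genus at least two. For Lebesgue almost every $\lambda$, the interval exchange defined by $(\lambda,\pi)$ is topologically mixing. In every stratum of genus at least two, the vertical flow of almost every translation surface is topologically mixing. Almost all these maps and flows satisfy $\mathcal E(N)\leq N^{o(1)}$ for all $f_1,f_2,\eps$.
\item[(ii)] Let $\tau$ be a primitive substitution whose Perron eigenvalue $\theta$ has a Galois conjugate $\theta'\neq\theta$ with $|\theta'|>1$. Consider its subshift, or its suspension flow with any positive roof vector $h$. This action is topologically mixing if and only if it has no rotation factor. In that case $\mathcal E(N)\leq(\log N)^{O(1)}$ for all $f_1,f_2,\eps$.
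\end{itemize}
\end{teo}

{\bf Remark 1:} The assumption on the genus cannot be dropped, since no exchange of three intervals is topologically mixing \cite{BC}.

{\bf Remark 2:} Substitution systems whose other eigenvalues all lie in the open unit disk have rotation factors \cite{Ho,CS}. So, on any alphabet, weak mixing and topological mixing are equivalent when the characteristic polynomial is irreducible and has no root of modulus one. Assertion (ii) also allows reducible matrices. It says nothing when $\theta$ is a Salem number, or when $\theta$ is a Pisot number (possibly an integer) and another factor of the characteristic polynomial has large roots. On two letters the latter case is settled in \cite{KSS}.

{\bf Remark 3:} For typical interval exchanges and translation flows, the known rates of weak mixing \cite{AFS,BS2,Fo2} give $\mathcal E(N)\leq N^{1-c}$ for some $c>0$ and large $N$. Much smaller exceptional sets were known for Chacon's map \cite{PP}.
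\medskip

{\it Proof of Theorem \ref{theorem}.} In (ii), a rotation factor clearly prevents topological mixing. If there is none, the action is weakly mixing, because its eigenfunctions can be taken continuous (\cite{Ho} and \cite[Theorem 2.3]{CS}; see \cite[Section 1]{KSS}). In (i), almost all the systems are weakly mixing by \cite[Theorems A and B]{AF}. So we only consider weakly mixing actions.

For a flow, the spectral measure of every $g_V$ then has no atoms. We replace a $\mz$-action by its suspension with roof $\one=(1,\dots,1)$, and we use only integer times and boxes with integer endpoints. The eigenfunctions of this suspension depend only on the fibre coordinate. They are orthogonal to $g_V$, whose spectral measure again has no atoms.

For the data constructed below, every non-empty open set contains a box, and the indicators of boxes span a dense subspace of $L^2$. By Corollary \ref{corr} and Proposition \ref{criterion}, it suffices to prove the following.
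\smallskip

$(*)$ {\it The data is balanced and has excess. Every $g_V$ whose spectral measure has no atoms is diffuse, and strongly diffuse in case (ii).}
\bigskip

(i) We fix $\pi$ and an arbitrary positive roof vector $h$, and prove $(*)$ for almost every $\lambda$. The choice $h=\one$ gives interval exchanges. Translation flows follow from (R1) below and Fubini's theorem, all the properties involved being Borel.

We use Rauzy--Veech induction; see \cite{Vi} and \cite[Section 4]{AF}. A finite path $\gamma$ from $\pi$ in the Rauzy diagram determines a non-negative matrix $B_\gamma\in GL_d(\mz)$. If $\lambda$ follows $\gamma$, the lengths $\lambda'$ of the induced exchange satisfy $\lambda=B_\gamma^t\lambda'$. The new return times are $B_\gamma h$, and the itineraries of the induced intervals depend only on $\gamma$. Between normalized length vectors, the map $\lambda'\mapsto\lambda$ has Jacobian $\langle B_\gamma\one,\lambda'\rangle^{-d}$. We need five known facts.

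\begin{itemize}
\item[(R1)] There is a rational subspace $\Hh\subseteq\mr^d$, of dimension twice the genus, with $B_\gamma\Hh=\Hh$ for every loop $\gamma$ at $\pi$. The matrices $B_\gamma^t$ of these loops act on $\Hh^\perp$ through a finite group. Almost every translation flow in a stratum is a suspension with $h\in\Hh$, for one of finitely many $\pi$, and null sets of pairs $(\lambda,h)$ give null sets of surfaces \cite{V1,V2}.
\item[(R2)] Zorich's acceleration of the induction has an invertible extension to zippered rectangles, with a finite invariant measure in the Lebesgue class. A point of this extension over $(\lambda,\pi)$ carries a positive vector $h'\in\Hh$, whose direction has an absolutely continuous law and is transformed by the matrices $B_\gamma$ \cite{V1,Zo}.
\item[(R3)] Oseledets' theorem applies to this acceleration, and the first two exponents satisfy $\chi_1>\chi_2>0$. Vectors orthogonal to $\lambda$ have exponent at most $\chi_2$, and $\Hh$ contains a vector with exponent $\chi_2$ \cite{Zo,V3,Fo}. The matrices of single accelerated steps grow subexponentially, so growth rates relative to $\|B_\gamma\|$ are the same along all initial paths $\gamma$.
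\item[(R4)] Let $E^{cs}(\lambda)\subset\Hh$ be the space of vectors with exponent at most $0$. An affine line of $\Hh$ which does not contain $0$ is disjoint from $E^{cs}(\lambda)$ for almost every $\lambda$ \cite[Theorem 5.1]{AF}.
\item[(R5)] There are $c,C>0$ such that, conditionally on any initial path $\gamma$, with probability at least $c$ the path of $\lambda$ extends $\gamma$ to some $\gamma'$ for which $\|B_{\gamma'}\|\leq C\|B_\gamma\|$ and the ratios of the entries of $B_{\gamma'}\one$ are at most $C$ \cite[Corollary 1.7]{Ke}.
\end{itemize}

The argument has five steps.
\medskip

{\it Step 1: The data.} Fix a loop $\gamma_*$ at $\pi$ such that the entries of $B_{\gamma_*}$ are at least $2$ and all its itineraries begin with the same letter. To get one, follow a typical $\lambda$ until the entries are large and the induced interval lies in the first interval, and then return to $\pi$.

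Cut the path of $\lambda$ into successive {\it segments}, each one the shortest initial part of the remaining path which ends with $\gamma_*$. If $\gamma$ ends with $\gamma_*$, the ratios of the entries of $B_\gamma x$ are bounded uniformly over positive vectors $x$. By the formula for the Jacobian, conditionally on any number of initial segments, the law of $\lambda'$ has a density between two fixed positive constants. We call such laws {\it admissible}.

By (R5) and the same formula, after any initial path, a copy of $\gamma_*$ is completed with probability at least $c$ before the norm is multiplied by $C$. One step of the induction multiplies the norm by a bounded factor. Iterating, the matrix $B$ of the first segment satisfies $\|B\|>C^j$ with probability at most $(1-c)^j$. Hence
\begin{equation}\label{moment}
\int\|B\|^{\alpha_0}\,d\lambda<\infty\qquad\text{for some }\alpha_0>0 .
\end{equation}

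Let $L\geq2$ be the integer chosen in Step 2. Let $\Cc_n$ be the induced interval after $nL$ segments, and $\Ff_n$ the $\sigma$-algebra generated by these segments. Property (B1) holds with $C_0$ depending only on $h$ and $\gamma_*$. By (\ref{moment}), the moments of $\log\|M_n\|$ given $\Ff_n$ are bounded. Thus $\log\|M_n\|=o(n)$ almost surely, which gives (B2) because $H_n\geq2^nH_0$.

Call $n$ {\it regular} if the path from level $n$ to level $n+1$ is $\gamma_*^L$. Given $\Ff_n$, this has probability at least some $p>0$. So there are infinitely many regular $n$, which gives (B3). For a regular $n$ and any letter $b$, the choice of $\gamma_*$ shows that Lemma \ref{basic}(i) applies with $q=(B_{\gamma_*}h_n)(b)$. Since $B_{\gamma_*}$ is unimodular, we get
\begin{equation}\label{loss}
m_{n+1}(\omega)\leq\big(1-c\,\tn{\omega h_n}^2\big)m_n(\omega)\qquad\text{for regular }n.
\end{equation}

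We shall use the {\it law of large numbers} in the following form: if $\ell$ is fixed and the variables $X_n$ are $\Ff_{n+\ell}$-measurable and bounded in $L^2$, then the averages of $X_n-\me(X_n|\Ff_n)$ tend to $0$ almost surely. This is the martingale law of large numbers, applied to each residue class modulo $\ell$.
\medskip

{\it Step 2: Lines move away from the origin.} This step follows \cite[Section 3]{AF}. Let $D(z,x)$ be the distance from $z$ to $\mr x$, and $M$ the matrix of the first $L$ segments. We claim that $L$ and $\alpha\in(0,1)$ can be chosen so that
\begin{equation}\label{drift}
\int D(Mz,Mx)^{-\alpha}d\nu\leq\Big(1-\frac\alpha2\Big)D(z,x)^{-\alpha},\qquad\int\|M^{-1}\|^\alpha d\nu\leq C,
\end{equation}
for every admissible law $\nu$, every positive $x\in\Hh$ whose entries have ratios at most $C_0$, and every $z\in\Hh\setminus\mr x$.

We may assume that $x$ and $z$ are orthogonal unit vectors, so that $(z,x)$ ranges over a compact set. Let $w(\lambda)$ be the point of the line $z+\mr x$ which is orthogonal to $\lambda$. It is bounded and Lipschitz in $(z,x)$, uniformly in $\lambda$. Given $\eps>0$, (R4) and compactness provide $t>0$, independent of $(z,x)$, such that $w(\lambda)$ is at distance at least $t$ from $E^{cs}(\lambda)$ outside a set of measure $\eps$.

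Exponential growth in Oseledets' theorem is uniform on compact subsets of $\Hh\setminus E^{cs}(\lambda)$, and $\|M\|\geq2^L$. So, for large $L$, we have $|Mw(\lambda)|\geq e^{\chi L}$ outside a set of measure $2\eps$, where $\chi>0$ does not depend on $\eps$. The vector $Mw(\lambda)$ is orthogonal to the positive vector $\lambda'$, while the entries of $Mx$ are positive and comparable. Hence
$$D(Mz,Mx)=D(Mw(\lambda),Mx)\geq c|Mw(\lambda)| .$$

Put $X=\log D(Mz,Mx)$. Since $\|M^{-1}\|\leq\|M\|^{d-1}$, we have $|X|\leq d\log\|M\|$, and therefore $\int X^2d\nu\leq CL^2$. It follows that
$$\int X\,d\nu\geq(\chi L-C)(1-C\eps)-CL\sqrt\eps\geq1$$
if $\eps$ is small and $L$ is then large. Fix this $L$. For small $\alpha$, (\ref{drift}) follows from (\ref{moment}) and the inequality $e^{-\alpha X}\leq1-\alpha X+\alpha^2X^2e^{\alpha|X|}$.
\medskip

{\it Step 3: Excess.} Put $B_n=M_{n-1}\cdots M_0$, whose norm is comparable to $H_n$. A vector $w\in\Hh$ with exponent $\chi_2$ satisfies (E1) with $\beta=\chi_2/\chi_1$. As $w_n\in\Hh$, in (E2) we only have to exclude the integer vectors $v\notin\Hh^\perp$.

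Since $\Hh$ is rational, the orthogonal projections of these vectors on $\Hh$ are bounded away from $0$. So almost every $h'\in\Hh$ satisfies, for some $c>0$,
\begin{equation}\label{dioph}
|\langle v,h'\rangle|\geq c\,|h'|\,|v|^{-d-1}\qquad\text{for all }v\in\mz^d\setminus\Hh^\perp .
\end{equation}
By (R2) and Poincar\'e recurrence, for almost every $\lambda$ there is a positive $h'\in\Hh$ such that $B_\gamma h'$ satisfies (\ref{dioph}), with the same $c$, for infinitely many initial loops $\gamma$.

For such a loop, let $n$ be the first level reached after it. Then $B_n=AB_\gamma$, where $A$ is the matrix of a loop and $\|A\|\leq C\|M_{n-1}\|=H_n^{o(1)}$. Applying the inequality to $A^tv$ gives $|\langle v,B_nh'\rangle|\geq H_n^{1-o(1)}|v|^{-d-1}$. Rescale $h'$ so that $h-h'$ is orthogonal to $\lambda$. By (R3), $|h_n-B_nh'|\leq H_n^{\beta+o(1)}$. For $v\in\mz^d\setminus\Hh^\perp$ with $|v|\leq H_n^\eta$, we obtain
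$$|\langle v,h_n\rangle|\geq H_n^{1-(d+1)\eta-o(1)}-H_n^{\eta+\beta+o(1)}>H_n^\eta ,$$
provided that $(d+2)\eta<1-\beta$ and $n$ is large. This proves (E2).
\medskip

{\it Step 4: Resonant frequencies have little weight.} We define a closed discrete set $Z_0\subset\mr$. If $h\in\Hh$, let $Z_0=\{\omega:\omega h\in\mz^d\}$. Otherwise, choose an integer vector $b\in\Hh^\perp$ with $\langle b,h\rangle\neq0$ and let $Z_0=\langle b,h\rangle^{-1}\mz$.

Fix a box $V$ and a compact set $\Kk$ from a sequence exhausting $\mr\setminus Z_0$. A box is specified by finitely many segments, a letter and a rational interval, so there are countably many choices. With $m_n$ defined by $g_V$, let $r_n(\delta)$ be the supremum of $\sum_{\omega\in Z}m_n(\omega)^2$ over the $1/H_n$-separated subsets $Z$ of $\{\omega\in\Kk:\tn{\omega h_n}\leq\delta\}$. We claim that almost surely, for every $\eps>0$,
\begin{equation}\label{rare}
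\text{the upper density of }\{n:r_n(\delta)>\eps\}\text{ tends to $0$ as }\delta\to0 .
\end{equation}

If $h\notin\Hh$, the integer vectors $b_n=(B_n^t)^{-1}b$ are bounded by (R1), and $\langle b_n,\omega h_n\rangle=\omega\langle b,h\rangle$. So $\tn{\omega h_n}$ is bounded below on $\Kk$, and $r_n(\delta)=0$ for small $\delta$. This is Veech's observation \cite{V2}.

Assume now that $h\in\Hh$. We construct a Lyapunov function in the spirit of \cite{EM}, weighted by the spectrum. Let $m_n^*$ be the sum of the functions $m_n$ defined by $1$ and by $1_V$. It dominates the one defined by $g_V$, and it is $\Ff_n$-measurable because it does not involve $\mu(V)$. Choose $\delta_0<1/4$ such that every integer point within $\delta_0$ of $\Hh$ lies in $\Hh$. Put
$$f_n(z)=\sup\{m_n^*(\omega)^2:\omega\in\Kk,\ |\omega h_n-z|\leq\delta_0\},\qquad\Phi_n=\sum_zf_n(z)\,D(z,h_n)^{-\alpha}.$$
The sum runs over the finitely many $z\in\mz^d$ for which such an $\omega$ exists. They lie in $\Hh$. For $n$ at least some non-random $n_1$, none of them lies in $\mr h_n$: the equality $z=\omega_0h_n$ would give a point $\omega_0\in Z_0$ within $\delta_0/H_n$ of $\Kk$. Frequencies attached to different $z$ are at least $1/(2|h_n|)$ apart, so Lemma \ref{basic}(ii) gives $\sum_zf_n(z)\leq C$.

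Consider a term of $\Phi_{n+1}$, and write its index as $M_nz$ with $z\in\mz^d$. Let $\omega\in\Kk$ satisfy $|\omega h_{n+1}-M_nz|\leq\delta_0$, and write $\omega h_n-z=th_n+x$ with $|x|=D(z,h_n)$. Then $|t||h_{n+1}|\leq\delta_0+\|M_n\||x|$. Since $|h_{n+1}|\geq2|h_n|$ and $|h_{n+1}|\geq c\|M_n\||h_n|$, we get
$$|\omega h_n-z|\leq\delta_0/2+C\,D(z,h_n).$$
Let $\delta_1=\delta_0/(2C)$. If $D(z,h_n)\leq\delta_1$, this inequality and $m_{n+1}^*\leq m_n^*$ show that $f_{n+1}(M_nz)\leq f_n(z)$. Otherwise $D(M_nz,h_{n+1})\geq\delta_1/\|M_n^{-1}\|$. Therefore
$$\Phi_{n+1}\leq\sum_zf_n(z)\,D(M_nz,M_nh_n)^{-\alpha}+C\|M_n^{-1}\|^\alpha ,$$
and (\ref{drift}) yields
$$\me(\Phi_{n+1}|\Ff_n)\leq(1-\alpha/2)\Phi_n+C .$$

On each atom of $\Ff_{n_1}$, the variables $\sqrt{\Phi_n}$ are thus bounded in $L^2$. They satisfy $\me(\sqrt{\Phi_{n+1}}\,|\Ff_n)\leq\sqrt{1-\alpha/2}\,\sqrt{\Phi_n}+C$. By the law of large numbers, their averages are almost surely bounded. Finally, $r_n(\delta)\leq\delta^\alpha\Phi_n$ for $\delta\leq\delta_0$, because distinct points of $Z$ give distinct integer vectors $z$ with $D(z,h_n)\leq\delta$. This proves (\ref{rare}).
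\medskip

{\it Step 5: $g_V$ is diffuse.} Assume that the spectral measure of $g_V$ has no atoms, and let $0<\eps<1$. The constants $C$ below do not depend on $\eps$. We can choose $\Kk$ so that $\sigma_I(\mr\setminus\Kk)\leq\eps$ for all long $I$. Indeed, Lemma \ref{basic}(iii) handles the large frequencies, and items (ii) and (iv) handle small neighborhoods of the finitely many remaining points of $Z_0$.

Choose $\delta$ so that the upper density in (\ref{rare}) is at most $p\eps^2/4$. Then take $\ell$ large, in particular with $(1-c\delta^2)^{p\ell/4}\leq\eps$, and then $\Lambda$ large. Outside a set $\Bb$ of upper density at most $3\eps^2$, every $n$ satisfies:
\begin{itemize}
\item the set $J$ of regular $i\in[n,n+\ell)$ with $r_i(\delta)\leq\eps$ has at least $p\ell/4$ elements;
\item $H_{n+\ell}\leq\Lambda H_{n-1}$.
\end{itemize}
Indeed, given $\Ff_{n-1}$, the window $[n,n+\ell)$ has fewer than $p\ell/2$ regular indices with probability $O(1/\ell)$, and the second condition fails with probability $O(\ell/\log\Lambda)$. The law of large numbers turns these bounds into bounds on densities. By Markov's inequality, the windows with more than $p\ell/4$ indices such that $r_i(\delta)>\eps$ have upper density at most $\eps^2$.

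For large $k$, define $n=n(k)$ by $H_{n-1}<2^k\leq H_n$. We have $n(k)\leq k+C$. Each $n$ comes from at most $1+\log_2(H_n/H_{n-1})$ values of $k$, and the squares of these numbers have bounded averages by the law of large numbers. By the Cauchy--Schwarz inequality, $\{k:n(k)\in\Bb\}$ has upper density at most $C\eps$.

Let $k$ be large with $n=n(k)\notin\Bb$. Put $Q=\Lambda/\eps$, and let $\Omega$ be $(k,Q)$-thin. Form $Z$ by taking one point of $\Omega\cap\Kk$ in each $k$-cell which meets this set. Then $Z$ is a union of two $1/H_n$-separated sets. Let $Z'$ be the set of $\omega\in Z$ such that $\tn{\omega h_i}\leq\delta$ for at least half of the $i\in J$. Monotonicity of $m_i$ and (\ref{loss}) give, respectively,
$$\sum_{Z'}m_{n+\ell}^2\leq\frac2{\#J}\sum_{i\in J}2r_i(\delta)\leq4\eps,\qquad\sum_{Z\setminus Z'}m_{n+\ell}^2\leq\eps\sum_Zm_n^2\leq C\eps .$$
Apply Lemma \ref{basic}(ii) at level $n+\ell$, with $W=2^kQ\geq H_{n+\ell}/\eps$. We get $\sigma_I(\Omega)\leq C\eps$ whenever $|I|\geq2^kQ$. Thus $g_V$ is diffuse, and (i) is proved.
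\bigskip

(ii) Replacing $\tau$ by a power, we may assume that its matrix $M$ has entries at least $2$, and that all the words $\tau(a)$ contain a common word of length at least two which begins and ends with the same letter. The hypothesis is preserved, since $1<|\theta'|<\theta$. The subshift $X$ is aperiodic because $\theta$ is irrational. By recognizability \cite{Mo}, the sets $\Cc_n=\tau^n(X)$, with pieces $\tau^n([a])$, form a combinatorial data with $M_n=M$. It is balanced.

Let $u$ be a positive eigenvector of $M$ with entries in $\mz[\theta]$. For some $\kappa_0>0$ and $0<\eps_0<1/2$,
\begin{equation}\label{PF}
h_n=\kappa_0\theta^nu+O(\theta^{(1-2\eps_0)n}).
\end{equation}

{\it Step 1: Excess.} Let $w$ be the image of $u$ under the conjugation $\theta\mapsto\theta'$. Then $w_n=\theta'^nw$, and (E1) holds with $\beta=\log|\theta'|/\log\theta$. If $v\in\mz^d$ and $\langle v,w\rangle\neq0$, then $\langle v,u\rangle$ is a non-zero algebraic integer whose conjugates are $O(|v|)$. So $|\langle v,u\rangle|\geq c|v|^{-d}$. With (\ref{PF}), this gives (E2) as soon as $(d+1)\eta<2\eps_0$.
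\medskip

{\it Step 2: An arithmetic lemma.} The randomness used in (i) is replaced by the following statement. A lower bound of order $\log t$ is elementary (compare \cite{BS}), but we need more. We obtain it from the subspace theorem, as is done for lacunary series in \cite{CZ}.

\begin{lem}\label{arith}
There is $\delta>0$ such that, uniformly in $\xi\in[1,\theta]$,
$$\frac1{\log t}\,\#\{0\leq j<t:\tn{\xi\theta^j}>3\delta\}\longrightarrow\infty\qquad(t\to\infty).$$
\end{lem}

\begin{proof}
We use Evertse's theorem \cite[Theorem 2]{Ev}. Consider a number field of degree $D$, with absolute values normalized so that the product formula holds and $\prod_{v|\infty}|x|_v=|{\rm Norm}(x)|^{1/D}$. Let $S$ be a finite set of places containing the infinite ones, and let $v_0\in S$, $s\geq0$ and $\eps>0$. There is $c>0$ such that all algebraic integers $x_0,\dots,x_s$ of the field with no vanishing non-empty subsum satisfy
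$$|x_0+\dots+x_s|_{v_0}\prod_{i=0}^s\prod_{v\in S}|x_i|_v\geq c\,R^{-\eps}\max_i|x_i|_{v_0},$$
where $R$ is the largest modulus of a conjugate of one of the $x_i$.

Let $P(x)=\sum p_ix^i$ be the minimal polynomial of $\theta$, of degree $D$, and write $P(x)/(x-\theta')=\sum c_ix^i$, with $c_i\in\mz[\theta']$. Let $k_j$ be an integer nearest to $\xi\theta^j$, and put
$$z_j=\sum_ip_ik_{j+i}\in\mz,\qquad y_j=\sum_ic_ik_{j+i}\in\mz[\theta'] .$$
Then $y_{j+1}=\theta'y_j+z_j$. Both polynomials vanish at $\theta$, so $z_j$ and $y_j$ are bounded. If $3\delta\sum|p_i|<1$, then $z_j=0$ unless $\tn{\xi\theta^i}>3\delta$ for some $i\in[j,j+D]$. The conjugation $\theta'\mapsto\theta$ sends $y_j$ to $\xi\theta^jP'(\theta)+O(1)$, and all the conjugates of $y_j$ are $O(\theta^j)$. Hence, for large $j$, we have $y_j\neq0$ and $|y_j|\geq\theta^{-Dj}$.

Fix an integer $\Lambda$ with $|\theta'|^{\Lambda-1}>\theta^{3D}$. It suffices to show that, for every $r$ and all large $n$, uniformly in $\xi$, more than $r$ of the $z_j$ with $n\leq j<\Lambda n$ are non-zero. If not,
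$$y_{\Lambda n}=x_0+x_1+\dots+x_s,\qquad s\leq r,$$
where $x_0=\theta'^{(\Lambda-1)n}y_n$ and the other terms have the form $z_j\theta'^{\Lambda n-1-j}$ with $j\geq n$. After the conjugation $\theta'\mapsto\theta$, the term $x_0$ has order $\theta^{\Lambda n}$ and the others are $O(\theta^{(\Lambda-1)n})$. So no subsum containing $x_0$ vanishes. After deleting terms, we may assume that no subsum vanishes.

Let $S$ consist of the infinite places of $\mathbb Q(\theta')$ and those dividing $\theta'$, and let $v_0$ be the place of the given embedding in $\mathbb C$. Since $\theta'$ is an $S$-unit, the double product is $O(\theta^n)$. Also $R=O(\theta^{\Lambda n})$. With $\eps=1/\Lambda$, Evertse's theorem gives
$$|y_{\Lambda n}|\geq c\,\theta^{-2Dn}|x_0|\geq c\,\big(\theta^{-3D}|\theta'|^{\Lambda-1}\big)^n .$$
For large $n$ this contradicts the boundedness of $y_j$.
\end{proof}

{\it Step 3: Two nearby frequencies cannot both resonate.} By the choice of the power of $\tau$, Lemma \ref{basic}(i) applies at each level $n$ with a distance
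$$q_n=\kappa\theta^n+O(\theta^{(1-2\eps_0)n}),\qquad\kappa>0 .$$
Call $n$ {\it active} for $\omega$ if $\tn{\omega q_n}>\delta$. In that case $m_{n+1}(\omega)\leq e^{-c_1}m_n(\omega)$, with $c_1>0$ fixed. Call a window $[j,j+t)$ {\it rich} for $\omega$ if it contains at least $(\log t)/c_1$ active integers. Then
\begin{equation}\label{rich}
m_{j+t}(\omega)\leq m_j(\omega)/t .
\end{equation}

Two distinct frequencies {\it split at} the unique integer $j$ for which $\xi=\kappa\theta^j|\omega-\omega'|$ lies in $[1,\theta)$. For $0\leq i\leq\eps_0j$, we then have
$$|\omega-\omega'|\,q_{j+i}=\xi\theta^i+O(\theta^{-\eps_0j}).$$
If $j$ is large and $\tn{\xi\theta^i}>3\delta$, then $j+i$ is active for $\omega$ or for $\omega'$. So Lemma \ref{arith} provides $t_0$ with the following property: {\it if $\omega$ and $\omega'$ split at $j$ and $t_0\leq t\leq\eps_0j$, then $[j,j+t)$ is rich for one of them.}
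\medskip

{\it Step 4: $g_V$ is strongly diffuse.} Assume that the spectral measure of $g_V$ has no atoms. Let $L\geq t_0$ be a large integer and $Q=\theta^{4L}$. We show that every large $k$ is $(C/L,Q)$-good, with $C$ independent of $L$.

Let $\Omega$ be $(k,Q)$-thin and $|I|\geq2^kQ$. By Lemma \ref{basic}(iii), we may assume that $\Omega\subset[-L,L]$. Define $n$ by $H_{n-1}<2^k\leq H_n$, and put $W=\kappa\theta^{n+2L}$, so that $W\leq|I|$. Let $j_0=\lceil L/\eps_0\rceil$. For $j_0\leq j\leq n+2L$, put
$$t_j=\min\big(\lfloor\eps_0j\rfloor,\ L+\lfloor\max(n-j,0)/2\rfloor\big)\ \geq L .$$
Let $E_j$ be the set of $\omega\in[-L,L]$ for which $j$ is the largest index in this range whose window $[j,j+t_j)$ is rich. Let $E_*$ be the set of those for which no such window is rich. By Step 3, two points of $E_j$ cannot split at an index in $(j,n+2L]$, and two points of $E_*$ cannot split at an index in $[j_0,n+2L]$.

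Suppose first that $j<n$. Two points of $E_j$ are either less than $1/W$ or at least $\theta^{-j}/\kappa$ apart. So $E_j\subseteq Z+[-1/W,1/W]$, where $Z$ is a maximal $\theta^{-j}/\kappa$-separated subset of $E_j$. By (\ref{rich}) and Lemma \ref{basic}(ii), $\sum_Zm_{j+t_j}^2\leq Ct_j^{-2}$. Moreover $j+2t_j\leq n+2L$, so $H_{j+t_j}/W\leq C\theta^{-t_j}$. Lemma \ref{basic}(ii) at level $j+t_j$ now gives $\sigma_I(E_j)\leq Ct_j^{-2}$, and hence
$$\sum_{j_0\leq j<n}\sigma_I(E_j)\leq C/L .$$

In the same way, $E_*\subseteq Z+[-1/W,1/W]$ for a $\theta^{-j_0}/\kappa$-separated set $Z\subset[-L,L]$, whose cardinality is bounded independently of $k$. Items (ii) and (iv) of Lemma \ref{basic}, at level $n$, give
$$\sigma_I(E_*)\leq o(1)+C\theta^{-4L}\qquad(k\to\infty).$$

Finally, let $\Omega'=\Omega\cap\bigcup_{j\geq n}E_j$, and form $Z$ by taking one point of $\Omega'$ in each $k$-cell which meets it. By (\ref{rich}), $\sum_Zm_{n+3L}^2\leq L^{-2}\sum_Zm_n^2\leq CL^{-2}$. Lemma \ref{basic}(ii) at level $n+3L$, with $2^kQ$ in place of $W$, gives
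$$\sigma_I(\Omega')\leq CL^{-2}+C\theta^{-2L}.$$

Adding the three estimates, we get $\sigma_I(\Omega)\leq C/L$ for every large $k$. This proves $(*)$ in case (ii), and the theorem.
\hfill$\Box$

\end{document}
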